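\documentclass[a4paper, 12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\dv}{div}

\title[Multiplicity bounds for planar domains]{Rational functions and multiplicity bounds for eigenvalues of planar domains}
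\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the multiplicity of the $k$-th Dirichlet eigenvalue of a bounded planar domain does not exceed the least odd prime $p\geqslant k$. It is therefore at most $k+o(k)$, which is asymptotically half of the bound given by the classical nodal arguments. No assumption is made on the boundary or on the number of holes. The same estimate holds for Schr\"odinger operators and, on Lipschitz domains, for the Neumann, Robin and Steklov problems.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

\subsection{Overview of multiplicity bounds in dimension two.}

Let $\Omega\subset\R^2$ be a domain, that is, a connected open set, and assume that it is bounded. Let
\[
\lambda_1<\lambda_2\leqslant\lambda_3\leqslant\ldots
\]
be its Dirichlet eigenvalues. Throughout the article, eigenvalues are repeated according to multiplicity and labelled starting from $1$, whatever the boundary condition. A classical problem asks how large $\mult(\lambda_k)$ can be.

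Cheng~\cite{Cheng} discovered that on a closed surface the multiplicity of the $k$-th eigenvalue is bounded in terms of $k$ and the genus. Besson~\cite{Besson} obtained a bound which is linear in $k$, and Nadirashvili~\cite{Nadirashvili} refined and extended it. For the sphere and for planar domains these results read
\[
\mult(\lambda_k)\leqslant 2k-1 .
\]
For $k\geqslant3$, the improvement
\begin{equation}\label{eq:classical}
\mult(\lambda_k)\leqslant 2k-3
\end{equation}
is due to M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and Nadirashvili~\cite{HHN} on the sphere, and to T.~Hoffmann-Ostenhof, Michor and Nadirashvili~\cite{HMN} for planar domains. B\'erard and Helffer~\cite{BH} re-examined these two papers and included the Neumann and Robin conditions. For $k\geqslant3$ they give detailed proofs of the bound $2k-2$ on smooth planar domains, and of~\eqref{eq:classical} on simply connected ones. For the Steklov problem on a planar domain with $l$ boundary components, bounds of the form $2k+O(1)$ and $k+O(l)$ are known from the work of Karpukhin, Kokarev and Polterovich~\cite{KKP}; see also Jammes~\cite{Jammes}.

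All of these bounds that are independent of the number of holes have the leading term $2k$. The reason is that raising the order of vanishing of an eigenfunction at a point costs two linear conditions and creates only one new nodal domain. We show that this leading term is not the true one, and that it can be halved.

For $k\geqslant 1$, let $p(k)$ be the least odd prime such that $p(k)\geqslant k$. By the theorem of Baker, Harman and Pintz~\cite{BHP},
\[
p(k)=k+O(k^{0.525}).
\]
Our main result is stated for the quadratic form
\begin{equation}\label{eq:q}
q(\varphi)=\int_\Omega\left(\abs{\nabla\varphi}^2-V\varphi^2\right)dA-\int_{\partial\Omega}\sigma\varphi^2\,ds,\qquad \varphi\in H,
\end{equation}
where $V\in\mathcal{C}^\infty(\Omega)\cap L^\infty(\Omega)$, in either of the following cases:
\begin{itemize}
\item[(D)] $H=H^1_0(\Omega)$ and the boundary term is absent;
\item[(R)] $\Omega$ is Lipschitz, $H=H^1(\Omega)$ and $\sigma\in L^\infty(\partial\Omega)$.
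\end{itemize}

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded domain and let $q$ be as above. Let $p$ be an odd prime. If the Morse index of $q$ is at most $p-1$, then the nullity of $q$ is at most $p$.
\end{theorem}

For vibrating membranes this has the following consequence.

\begin{theorem}\label{thm:membranes}
The Dirichlet eigenvalues of every bounded planar domain satisfy
\[
\mult(\lambda_k)\leqslant p(k)\qquad\text{for all } k\geqslant1 .
\]
In particular, $\mult(\lambda_k)\leqslant k$ if $k$ is an odd prime, and $\mult(\lambda_k)\leqslant k+O(k^{0.525})$ with an absolute constant. On a Lipschitz domain the same holds for the Neumann and Robin eigenvalues. In all cases $-\Delta$ may be replaced by $-\Delta+W$, with $W$ smooth and bounded.
\end{theorem}

For the Steklov problem we get the leading term $k$ with no dependence on the number of boundary components.

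\begin{theorem}\label{thm:Steklov}
Let $\Omega$ be a bounded Lipschitz planar domain and let $\rho\in L^\infty(\partial\Omega)$ be positive. The eigenvalues $0=\sigma_1<\sigma_2\leqslant\ldots$ of the problem $\Delta\varphi=0$ in $\Omega$, $\partial_\nu\varphi=\sigma\rho\varphi$ on $\partial\Omega$ satisfy $\mult(\sigma_k)\leqslant p(k)$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} is sharp for $p=3$. Indeed, the critical catenoid is conformal to a planar annulus, and its first nonzero Steklov eigenvalue is triple~\cite{FS}. We prove only upper bounds, and we do not determine the maximal multiplicity for general $k$. Nor do we know how to remove the passage from $k$ to $p(k)$ in our argument.
\end{remark}

The proof does not count nodal domains. A pair of eigenfunctions has a stream function, and we show that the number of its global minima, counted with their orders, is at most $k-1$. The tool for this is the twice iterated Moutard transformation, which Taimanov and Tsarev~\cite{TT} used to construct smooth potentials with prescribed zero modes. The minima then serve as the poles of an approximate rational function of degree at most $k-1$, which depends continuously and equivariantly on the pair. Finally we compare powers of Euler classes modulo $p$, in the spirit of the cohomological index of Fadell and Rabinowitz~\cite{FR}.

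This scheme requires a smooth operator on the sphere. Approximating a boundary value problem by such operators splits a multiple eigenvalue in general, unless one assumes a transversality hypothesis as in Colin de Verdi\`ere~\cite{CdV}. We avoid this hypothesis by letting the approximating operator depend on the pair of eigenfunctions. Only a double eigenvalue then has to be preserved, and for it transversality is automatic.

\subsection{Organization of the article.}
Section~\ref{sec:local} contains the local analysis of a pair of solutions near a minimum of its stream function. In Section~\ref{sec:Moutard} we bound the number of minima by the Morse index.

Section~\ref{sec:rational} is a cohomology computation for spaces of rational functions. It is combined with the previous results in Section~\ref{sec:families}, where we obtain an obstruction for families of operators on the sphere.

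In Section~\ref{sec:transfer} we build such a family from a form of large nullity on a planar domain, and we prove Theorem~\ref{thm:main}. Theorems~\ref{thm:membranes} and~\ref{thm:Steklov} are deduced in Section~\ref{sec:applications}. An approximation lemma is postponed to Appendix~\ref{appendix}.

\subsection{Notations.}
We identify $\Sph^2$ with $\CC\cup\{\infty\}$. We write $dv$ for the round area form, $dA$ for the Euclidean one, and $\Delta=\dv\nabla$. The rotation by $\pi/2$ is denoted by $\mathrm{J}$, and $\partial=\partial/\partial z$, $\bar\partial=\partial/\partial\bar z$. The disc $\{\abs z<r\}$ is $D_r$. The Morse index and the nullity of a quadratic form are denoted by $\ind$ and $\nul$.

Cohomology means \v{C}ech cohomology, which for manifolds is the usual one. The letter $p$ always denotes an odd prime, and homology and cohomology have coefficients in $\Fp$. If $\Sph^1$ acts freely on a metrizable space $X$, then $e\in H^2(X/\Sph^1)$ is the Euler class of the circle bundle $X\to X/\Sph^1$. Its sign will play no role.

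We often use strong unique continuation~\cite{Aronszajn}: on a connected open set, a nonzero solution of $\Delta\varphi+V\varphi=0$ with smooth $V$ vanishes to finite order at each point. In a conformal coordinate, the first nonzero term of its Taylor series is a harmonic polynomial.

\subsection{Setting for the problem.}
For $V\in\mathcal{C}^\infty(\Sph^2)$ we write $\ind(V)$ and $\nul(V)$ for the index and the nullity of the form $\int_{\Sph^2}(\abs{\nabla\varphi}^2-V\varphi^2)\,dv$. Its kernel consists of the solutions of
\begin{equation}\label{eq:S}
\Delta\varphi+V\varphi=0 .
\end{equation}
In a conformal coordinate this equation keeps its form, with $V$ multiplied by the conformal factor.

A \emph{pair} for $V$ is a function $f=u+iw$, where $u$ and $w$ are linearly independent real solutions of~\eqref{eq:S} on $\Sph^2$. The vector field $w\nabla u-u\nabla w$ is divergence free and $\Sph^2$ is simply connected. Hence there is a unique smooth function $\psi$ such that
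\begin{equation}\label{eq:stream}
\nabla\psi=w\,\mathrm{J}\nabla u-u\,\mathrm{J}\nabla w,\qquad \min_{\Sph^2}\psi=0 .
\end{equation}
We call $\psi$ the \emph{stream function} of $f$, and we put
\[
Z(f)=\psi^{-1}(0)\neq\varnothing .
\]
The stream function does not change when $(u,w)$ is transformed by an element of $\mathrm{SL}_2(\R)$. In particular, it does not change when $f$ is multiplied by an element of $\Sph^1$.

\section{Auxiliary results. Part I.}\label{sec:local}

\subsection{Minima of the stream function.}

\begin{lemma}\label{lem:minima}
Let $f$ be a pair and $\zeta\in Z(f)$. In a conformal coordinate $z$ centred at $\zeta$, there are an integer $n=n_\zeta\geqslant1$ and complex numbers $\alpha,\beta$ such that
\begin{equation}\label{eq:expansion}
f=\alpha z^n+\beta\bar z^n+O(\abs z^{n+1}),\qquad \abs\alpha>\abs\beta,
\end{equation}
and
\begin{equation}\label{eq:psi expansion}
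\psi=\tfrac12\left(\abs\alpha^2-\abs\beta^2\right)\abs z^{2n}+O(\abs z^{2n+1}).
\end{equation}
In particular, $Z(f)$ is finite.
\end{lemma}

\begin{proof}
Let $U$ and $W$ be the leading harmonic polynomials of $u$ and $w$ at $\zeta$, of degrees $a$ and $b$. If they are proportional, we subtract a multiple of $u$ from $w$. This changes neither $\psi$ nor the validity of the assertion. So we may assume that $U$ and $W$ are linearly independent, and then $a+b\geqslant1$.

In polar coordinates, \eqref{eq:stream} reads
\[
r\psi_r=uw_\theta-wu_\theta,\qquad \psi_\theta=r(wu_r-uw_r).
\]
Thus $\psi=\Psi+O(r^{a+b+1})$, where
\[
\Psi=\frac{UW_\theta-WU_\theta}{a+b},\qquad \Psi_\theta=(a-b)UW .
\]
If $a\neq b$, then $\Psi$ is nonzero and has mean value zero on circles. It therefore takes negative values, contrary to $\psi\geqslant0$.

Hence $a=b=n\geqslant1$ and $U+iW=\alpha z^n+\beta\bar z^n$. The independence of $U$ and $W$ means that $\abs\alpha\neq\abs\beta$. Finally, $UW_\theta-WU_\theta=n(\abs\alpha^2-\abs\beta^2)r^{2n}$. This gives~\eqref{eq:psi expansion}, and $\psi\geqslant 0$ forces $\abs\alpha>\abs\beta$.
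\end{proof}

\subsection{Sequences of solutions.}
A zero of the form~\eqref{eq:expansion} can split in a complicated way under perturbation. The next lemma shows that $\partial f$ nevertheless stays close to a polynomial of degree $n-1$, with a small relative error.

\begin{lemma}\label{lem:preparation}
Let $f_j$ be complex solutions of $\Delta f_j+V_jf_j=0$ near $0\in\CC$, with $V_j$ real. Assume that $V_j\to V$ and $f_j\to f$ in $\mathcal{C}^\infty$, where $f$ satisfies~\eqref{eq:expansion}. Let $\rho_j\to0$. Then there are polynomials $Q_j$ of degree $n-1$ such that $Q_j\to n\alpha z^{n-1}$ and
\[
\abs{\partial f_j-Q_j}\leqslant o(1)\abs{\nabla f_j}+C\abs{f_j}\qquad\text{on } D_{\rho_j}.
\]
\end{lemma}

\begin{proof}
By solving a Dirichlet problem on a small fixed disc, we find positive solutions $h_j$ of the same equations, with $h_j(0)=1$, which converge in $\mathcal{C}^1$ to a positive function. Write $f_j=u_j+iw_j$ and $v_j=u_j/h_j$. Then $\dv(h_j^2\nabla v_j)=0$. Since $v_j$ is real, it follows that
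\[
\abs{\bar\partial(\partial v_j)}\leqslant C\abs{\partial v_j}.
\]
The limit $v$ of $v_j$ satisfies $\partial v=az^{n-1}+O(\abs z^n)$, where $a=\frac n2(\alpha+\bar\beta)\neq0$.

Fix a small $r>0$. We use the similarity principle~\cite{Vekua}. Let $s_j$ be the Cauchy transform over $D_r$ of the bounded function $\bar\partial(\partial v_j)/\partial v_j$, taken to be zero where $\partial v_j=0$. Then $\abs{s_j}\leqslant Cr$, and $H_j=e^{-s_j}\partial v_j$ is holomorphic in $D_r$ and continuous up to the boundary. For large $j$,
\[
H_j=az^{n-1}(1+O(r))\qquad\text{on } r^2\leqslant\abs z\leqslant r .
\]
By Rouch\'e's theorem, $H_j$ has exactly $n-1$ zeros in $D_r$, and they lie in $D_{r^2}$. Let $P_j$ be the monic polynomial with these zeros. Then $H_j/(aP_j)=1+O(r)$ on $\partial D_r$, hence on $D_r$ by the maximum principle. Since $\partial u_j=(1+O(r))\partial v_j+O(\abs{u_j})$ on $D_r$, we obtain
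\[
\abs{\partial u_j-aP_j}\leqslant Cr\abs{\nabla u_j}+C\abs{u_j}\qquad\text{on }D_r,
\]
with $C$ independent of $r$ and of large $j$.

The same argument applies to $w_j$, with $a'=\frac n{2i}(\alpha-\bar\beta)$ and a monic polynomial $\tilde P_j$. Put $Q_j=aP_j+ia'\tilde P_j$ and note that $a+ia'=n\alpha$. It remains to let $r=r_j\geqslant\rho_j$ tend to zero sufficiently slowly.
\end{proof}

\section{The Moutard transformation and the Morse index.}\label{sec:Moutard}

\subsection{Invariance of the index.}
The transformation below is classical, see~\cite{TT}. We include the computation because we need its effect on the whole kernel.

\begin{lemma}\label{lem:Moutard}
Let $f=u+iw$ be a pair for $V$, with stream function $\psi$. Let $c>0$ and $\tau=\psi+c$. Then the potential $V_c=V+2\Delta\log\tau$ satisfies
\[
\nul(V_c)=\nul(V),\qquad \ind(V_c)=\ind(V).
\]
\end{lemma}

\begin{proof}
From~\eqref{eq:stream} we get
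\begin{equation}\label{eq:tau}
\Delta\tau=2\,\mathrm{J}\nabla u\cdot\nabla w,\qquad 2\nabla\tau\cdot\nabla u=u\Delta\tau,\qquad 2\nabla\tau\cdot\nabla w=w\Delta\tau .
\end{equation}
Consider the triples $(\varphi,A,B)$, where $\varphi$ solves~\eqref{eq:S} and
\[
\nabla A=\varphi\,\mathrm{J}\nabla u-u\,\mathrm{J}\nabla\varphi,\qquad \nabla B=\varphi\,\mathrm{J}\nabla w-w\,\mathrm{J}\nabla\varphi .
\]
They form a real vector space of dimension $\nul(V)+2$. Put
\[
F=\tau\varphi-wA+uB .
\]
Since $w\nabla A-u\nabla B=\varphi\nabla\tau$, we have
\[
\nabla F=\tau\nabla\varphi-A\nabla w+B\nabla u .
\]
Since $\nabla A\cdot\nabla w-\nabla B\cdot\nabla u=\varphi\Delta\tau-\nabla\varphi\cdot\nabla\tau$, taking the divergence gives
\[
\Delta F+VF=2\nabla\tau\cdot\nabla\varphi-\varphi\Delta\tau .
\]
Therefore, by~\eqref{eq:tau},
\begin{align*}
\tau^2(\Delta+V_c)\frac F\tau&=\tau(\Delta F+VF)-2\nabla\tau\cdot\nabla F+F\Delta\tau\\
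&=2A\,\nabla\tau\cdot\nabla w-2B\,\nabla\tau\cdot\nabla u+(F-\tau\varphi)\Delta\tau=0 .
\end{align*}
If $F=0$, then $\tau\varphi=wA-uB$ and $\tau\nabla\varphi=A\nabla w-B\nabla u$. Substituting these into the equations for $A$ and $B$ gives $\tau\nabla A=A\nabla\tau$ and $\tau\nabla B=B\nabla\tau$. So $A$ and $B$ are constant multiples of $\tau$, and they determine $\varphi$. The linear map $(\varphi,A,B)\mapsto F/\tau$ thus has a kernel of dimension at most $2$, and $\nul(V_c)\geqslant\nul(V)$.

Taking $\varphi=0$ and constant $A,B$, we see that $(w+iu)/\tau$ is a pair for $V_c$. The positive function $1/\tau$ differs from its stream function by a constant, and $V_c+2\Delta\log(1/\tau)=V$. The inequality just proved now gives $\nul(V)\geqslant\nul(V_c)$.

The potential $V_c$ is continuous in $c\in(0,\infty)$ and tends to $V$ uniformly as $c\to\infty$. The eigenvalues are continuous along this path and the nullity is constant, so the index is constant too.
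\end{proof}

\subsection{Counting the minima.}
As $c\to0$, the potential $V_c$ concentrates at every point of $Z(f)$, and each concentration point carries negative directions.

\begin{proposition}\label{prop:count}
If $f$ is a pair for $V$, then
\[
\sum_{\zeta\in Z(f)}n_\zeta\leqslant\sum_{\zeta\in Z(f)}(2n_\zeta-1)\leqslant\ind(V).
\]
\end{proposition}

\begin{proof}
Fix $\zeta\in Z(f)$ and use the notation of Lemma~\ref{lem:minima}. Put $z=\delta y$, where $\frac12(\abs\alpha^2-\abs\beta^2)\delta^{2n}=c$. By~\eqref{eq:psi expansion} and Taylor's formula, $\tau/c\to1+\abs y^{2n}$ in $\mathcal{C}^2_{\mathrm{loc}}(\CC)$ as $c\to0$. So, on any fixed $\varphi\in\mathcal{C}_c^\infty(\CC)$ in the variable $y$, the form associated with $V_c$ converges to
\[
\int_\CC\left(\abs{\nabla\varphi}^2-\frac{8n^2\abs y^{2n-2}}{(1+\abs y^{2n})^2}\varphi^2\right)dA
=\int_{\R\times\Sph^1}\left(\varphi_t^2+\varphi_\theta^2-\frac{2n^2}{\cosh^2nt}\varphi^2\right)dt\,d\theta ,
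\]
where $y=e^{t+i\theta}$. On the cylinder, $e^{il\theta}/\cosh nt$ is an eigenfunction of this form with eigenvalue $l^2-n^2$. The values $\abs l<n$ give a real space of dimension $2n-1$ on which the form is negative definite. It remains so after a cutoff at large $\abs t$.

For small $c$, the test functions attached to different points of $Z(f)$ have disjoint supports. Hence $\ind(V_c)\geqslant\sum(2n_\zeta-1)$, and Lemma~\ref{lem:Moutard} concludes the proof.
\end{proof}

\section{Auxiliary results. Part II.}\label{sec:rational}

\subsection{A compact space of rational functions.}
Let $\mathcal{H}$ be the Hilbert space of square integrable $(1,0)$-forms on $\Sph^2$. The circle acts freely on $\mathcal{H}\setminus\{0\}$ by multiplication. For $d\geqslant1$ define
\[
\mathcal{S}_d=\left\{\frac{dg}{\abs{dg}}\ \middle|\ g\text{ is a rational function},\ 1\leqslant\deg g\leqslant d\right\}\subset\mathcal{H},\qquad \mathcal{W}_d=\mathcal{S}_d/\Sph^1,
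\]
where $\abs{dg}$ is the pointwise norm for the round metric. We put $\mathcal{W}_0=\varnothing$. A meromorphic function with constant argument is constant. Hence $g_1$ and $g_2$ define the same point of $\mathcal{W}_d$ if and only if $g_2=ag_1+b$ with constants $a\neq0$ and $b$.

Regard $\CP^d$ as the projective space of binary forms of degree $d$. Let $E_d\to\CP^d$ be the vector bundle whose fibre over $[s]$ consists of the functions $r/s$ modulo constants, where $r$ is a binary form of degree $d$. Then $E_d=\mathcal{O}(1)^{d+1}/\mathcal{O}$. It has rank $d$ and total Chern class
\begin{equation}\label{eq:Chern}
c(E_d)=(1+h)^{d+1},
\end{equation}
where $h$ is the hyperplane class. Let $M_d$ be the bundle of lines in $E_d$. It is a compact complex manifold of dimension $2d-1$.

The natural map $\pi_d\colon M_d\to\mathcal{W}_d$ is surjective, and it is continuous by dominated convergence. In particular, $\mathcal{W}_d$ is compact. The class $\pi_d^*e$ is, up to sign, the first Chern class of the tautological line bundle. The preimage of $\mathcal{W}_d\setminus\mathcal{W}_{d-1}$ is the open set $O_d\subset M_d$ on which $r$ and $s$ are coprime. The map $\pi_d$ is closed and is injective on $O_d$, so it identifies $O_d$ with $\mathcal{W}_d\setminus\mathcal{W}_{d-1}$.

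We use two known results. Let $\Rat_d$ be the space of rational maps of degree $d$, and let $\Rat_d^*$ be the subspace of maps with a prescribed value at $\infty$.
\begin{itemize}
\item[(1)] The space $\Rat_d^*$ has the same homology as the Artin braid group $B_{2d}$ (Cohen, Cohen, Mann and Milgram~\cite{CCMM}).
\item[(2)] If $p$ is an odd prime and $2\leqslant l<2p$, then $B_l$ has the $\Fp$-homology of a circle. This is part of F.~Cohen's computation of the homology of braid groups~\cite{Cohen}.
\end{itemize}

\begin{lemma}\label{lem:stratum}
Let $1\leqslant d\leqslant p-1$. Then $H_c^i(O_d)=0$ unless $4d-4\leqslant i\leqslant4d-2$, and $H_c^{4d-4}(O_d)\cong H_2(O_d)$ is one-dimensional.
\end{lemma}

\begin{proof}
Evaluation at $\infty$ is a fibre bundle $\Rat_d\to\Sph^2$ with fibre $\Rat_d^*$. By (1), (2) and the Serre spectral sequence, the top nonzero cohomology group of $\Rat_d$ is $H^3$, and it is one-dimensional.

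The manifold $O_d$ is the quotient of $\Rat_d$ by the free action of the affine group $g\mapsto ag+b$, which is homotopy equivalent to $\Sph^1$. Let $H^t(O_d)$ be the top nonzero cohomology group of $O_d$. The Gysin sequence shows that the top nonzero group of $\Rat_d$ is $H^{t+1}(\Rat_d)\cong H^t(O_d)$. Hence $t=2$ and $\dim H^2(O_d)=1$. The lemma now follows from the Poincar\'e duality $H_c^i(O_d)\cong H_{4d-2-i}(O_d)$.
\end{proof}

\subsection{Vanishing of a power of the Euler class.}

\begin{proposition}\label{prop:Euler}
We have $e^{p-1}=0$ in $H^{2p-2}(\mathcal{W}_{p-1})$.
\end{proposition}

\begin{proof}
Put $d=\frac{p+1}2$. Then $2\leqslant d\leqslant p-1$ and $2p-2=4d-4$. Consider the exact sequences
\[
\ldots\to H_c^i(O_l)\to H^i(\mathcal{W}_l)\to H^i(\mathcal{W}_{l-1})\to H_c^{i+1}(O_l)\to\ldots
\]
By Lemma~\ref{lem:stratum}, $H_c^{4d-4}(O_l)=0$ for $d<l\leqslant p-1$. Hence the restriction from $\mathcal{W}_{p-1}$ to $\mathcal{W}_d$ is injective in degree $4d-4$, and it suffices to work on $\mathcal{W}_d$. The same sequences give $H^i(\mathcal{W}_{d-1})=0$ for $i>4d-6$. Therefore
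\[
H^{4d-4}(\mathcal{W}_d)\cong H_c^{4d-4}(O_d)\cong H_2(O_d)\cong\Fp .
\]

Define a linear functional on this group by
\[
I(\xi)=\left\langle h\smile\pi_d^*\xi,[M_d]\right\rangle .
\]
Under the isomorphism with $H_2(O_d)$, it is the evaluation of $h$. Take a pencil of binary forms of degree $d$ without common zeros. For each member $[s]$ of the pencil, the functions $r/s$ with $r$ in the pencil form a line in the fibre of $E_d$. These lines make up a two-sphere in $O_d$ that projects isomorphically onto a projective line in $\CP^d$. The class $h$ takes the value $1$ on it. Thus $I$ is nonzero, and hence injective.

The push-forward to $\CP^d$ of $(\pi_d^*e)^{2d-2}$ is, up to sign, the component of degree $d-1$ of the Segre class $c(E_d)^{-1}$, see~\cite[Chapter~3]{Fulton}. By~\eqref{eq:Chern},
\[
I(e^{p-1})=I(e^{2d-2})=\pm\binom{2d-1}{d-1}=\pm\binom{p}{(p-1)/2}=0\quad\text{in }\Fp . \qedhere
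\]
\end{proof}

\section{Families of solutions on the sphere.}\label{sec:families}

In the following theorem the potential is allowed to depend on the parameter. This freedom will be essential in Section~\ref{sec:transfer}.

\begin{theorem}\label{thm:family}
Let $X$ be a compact metrizable space with a free action of $\Sph^1$. For $x\in X$, let $f_x$ be a pair for a potential $V_x$ on $\Sph^2$. Assume that
\begin{itemize}
\item $V_x$ and $f_x$ depend continuously on $x$ in the $\mathcal{C}^\infty$ topology,
\item $f_{tx}=tf_x$ for all $t\in\Sph^1$,
\item $\ind(V_x)\leqslant p-1$ for all $x$.
\end{itemize}
Then $e^{p-1}=0$ in $H^{2p-2}(X/\Sph^1)$.
\end{theorem}

\subsection{Approximate rational functions.}
Let $\psi_x$ be the stream function of $f_x$, and let $\mathcal{J}_x$ be the Jacobian of $f_x\colon\Sph^2\to\CC$. In a conformal coordinate, $\mathcal{J}_x$ is a positive multiple of $\abs{\partial f_x}^2-|\bar\partial f_x|^2$. For $\varepsilon>0$ put
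\[
\omega_{x,\varepsilon}=(\varepsilon-\psi_x)_+\left(\varepsilon\mathcal{J}_x-\abs{f_x}^2\right)_+,\qquad
m_{x,\varepsilon}=\int\omega_{x,\varepsilon}\abs{\partial f_x}^2dA .
\]
Both are continuous in $x$ and invariant under $\Sph^1$. Near a point of $Z(f_x)$, formula~\eqref{eq:expansion} shows that $\mathcal{J}_x$ is comparable to $\abs z^{2n-2}$, while $\abs{f_x}^2=O(\abs z^{2n})$. Hence $m_{x,\varepsilon}>0$.

On the open set $\{\psi_x>\varepsilon\}$ consider the holomorphic $1$-form
\[
\gamma_{x,\varepsilon}(y)=\left(\int\frac{\omega_{x,\varepsilon}(z)\,\overline{\partial f_x(z)}}{(z-y)^2}\,dA(z)\right)dy .
\]
It does not depend on the choice of the stereographic coordinate, because $dz\,dy/(z-y)^2$ is M\"obius invariant. Fix a continuous function $\eta\colon[0,\infty)\to[0,1]$ that vanishes on $[0,2]$ and equals $1$ on $[3,\infty)$, and define
\[
\Phi_\varepsilon(x)=\eta(\psi_x/\varepsilon)\,\frac{\gamma_{x,\varepsilon}}{\abs{\gamma_{x,\varepsilon}}+\varepsilon m_{x,\varepsilon}}\in\mathcal{H}.
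\]
The map $\Phi_\varepsilon\colon X\to\mathcal{H}$ is continuous and satisfies $\Phi_\varepsilon(tx)=\bar t\,\Phi_\varepsilon(x)$.

\begin{lemma}\label{lem:limit}
Let $x_j\to x$ in $X$ and $\varepsilon_j\to0$. Then a subsequence of $\Phi_{\varepsilon_j}(x_j)$ converges in $\mathcal{H}$ to an element of $\mathcal{S}_{p-1}$.
\end{lemma}

\begin{proof}
We abbreviate the indices $x_j$ and $(x_j,\varepsilon_j)$ by $j$, and we put $Z=Z(f_x)$. Choose the coordinate so that $\infty\notin Z$. Since $\psi_j\to\psi_x$ uniformly, there are $\rho_j\to0$ such that $\{\psi_j\leqslant3\varepsilon_j\}$ lies in the union of the discs $\{\abs{z-\zeta}<\rho_j\}$, $\zeta\in Z$.

Fix $\zeta\in Z$ and write $n=n_\zeta$. For $G$ holomorphic near $\zeta$, put
\[
\ell_{j,\zeta}(G)=\int_{\abs{z-\zeta}<\rho_j}\omega_j\,\overline{\partial f_j}\,G\,dA,\qquad
m_{j,\zeta}=\int_{\abs{z-\zeta}<\rho_j}\omega_j\abs{\partial f_j}^2dA .
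\]
At the points of this disc where $\omega_j>0$, we have $|\bar\partial f_j|<\abs{\partial f_j}$ and $\abs{f_j}^2\leqslant C\varepsilon_j\abs{\partial f_j}^2$. So Lemma~\ref{lem:preparation} gives polynomials $Q_j\to n\alpha(z-\zeta)^{n-1}$ of degree $n-1$ such that
\begin{equation}\label{eq:Q}
Q_j=(1+o(1))\,\partial f_j\qquad\text{uniformly at these points.}
\end{equation}
In particular, $\ell_{j,\zeta}(Q_j)=(1+o(1))m_{j,\zeta}$. Put
\[
c_j=\max_{\zeta\in Z}\ \max_{0\leqslant l<n_\zeta}\abs{\ell_{j,\zeta}\big((z-\zeta)^l\big)} .
\]
The coefficients of $Q_j$ are bounded, and therefore
\begin{equation}\label{eq:mass}
0<m_j=\sum_{\zeta\in Z}m_{j,\zeta}\leqslant Cc_j .
\end{equation}
Along a subsequence, $\ell_{j,\zeta}((z-\zeta)^l)/c_j\to b_{\zeta,l}$ for all $\zeta\in Z$ and $0\leqslant l<n_\zeta$. The numbers $b_{\zeta,l}$ are not all zero.

Now fix $y\in\CC\setminus Z$ and let $G(z)=(z-y)^{-2}$. On a small fixed disc centred at $\zeta$, divide $G$ by the polynomial $(z-\zeta)Q_j$:
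\[
G=R_j+(z-\zeta)Q_jG_j,\qquad\deg R_j<n .
\]
This polynomial has degree $n$ and converges to $n\alpha(z-\zeta)^n$. By Cauchy's formula, the functions $G_j$ are uniformly bounded near $\zeta$, and $R_j$ converges to the Taylor polynomial
\[
\sum_{l<n}(l+1)\frac{(z-\zeta)^l}{(y-\zeta)^{l+2}}
\]
of $G$. By~\eqref{eq:Q} and~\eqref{eq:mass},
\[
\abs{\ell_{j,\zeta}\big((z-\zeta)Q_jG_j\big)}\leqslant C\rho_jm_{j,\zeta}=o(c_j).
\]
Summing over $\zeta$, we find that $\gamma_j/c_j\to dg$ pointwise on $\CC\setminus Z$, where
\[
g(y)=-\sum_{\zeta\in Z}\ \sum_{l<n_\zeta}\frac{b_{\zeta,l}}{(y-\zeta)^{l+1}} .
\]
The rational function $g$ is not constant. By Proposition~\ref{prop:count}, its degree is at most $\sum n_\zeta\leqslant p-1$.

By~\eqref{eq:mass} we have $\varepsilon_jm_j/c_j\to0$. Hence $\Phi_{\varepsilon_j}(x_j)\to dg/\abs{dg}$ almost everywhere. These forms have pointwise norm at most $1$, so they converge in $\mathcal{H}$.
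\end{proof}

\subsection{The obstruction.}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
The space $\mathcal{W}_{p-1}$ is a compact subset of the metrizable space $(\mathcal{H}\setminus\{0\})/\Sph^1$. Its cohomology is therefore the direct limit of the cohomology of its neighbourhoods~\cite[Section~6.6]{Spanier}. By Proposition~\ref{prop:Euler}, $e^{p-1}$ vanishes on some neighbourhood $\mathcal{U}$ of $\mathcal{W}_{p-1}$.

Lemma~\ref{lem:limit} and the compactness of $X$ give
\[
\lim_{\varepsilon\to0}\ \sup_{x\in X}\ \operatorname{dist}\big(\Phi_\varepsilon(x),\mathcal{S}_{p-1}\big)=0 .
\]
For small $\varepsilon$, the map $\Phi_\varepsilon$ therefore has no zeros and induces a map $X/\Sph^1\to\mathcal{U}$. The relation $\Phi_\varepsilon(tx)=\bar t\,\Phi_\varepsilon(x)$ shows that this map pulls $e$ back to $-e$. Thus $e^{p-1}=0$ on $X/\Sph^1$.
\end{proof}

\section{From a planar domain to the sphere.}\label{sec:transfer}

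Let $q$ be the form~\eqref{eq:q}. We regard $L^2(\Omega)$ as a subspace of $L^2(\Sph^2,dv)$ by extending functions by zero. Norms and orthogonality refer to this space. The form $q$ is closed and bounded below in $L^2(\Omega)$, and its spectrum is discrete. Let $\mathcal{N}$ be its negative spectral subspace, $\kappa=\dim\mathcal{N}$ its index, and $\mathcal{K}$ its kernel.

Fix a subspace $\mathcal{K}_0\subset\mathcal{K}$ of dimension at least $2$. Let $X$ be the compact manifold of orthonormal frames $x=(u_1,u_2)$ in $\mathcal{K}_0$. The circle acts freely on $X$ by multiplying $u_1+iu_2$. The aim of this section is the following statement.

\begin{proposition}\label{prop:transfer}
There are potentials $V_x$ on $\Sph^2$ and pairs $f_x$ for $V_x$, continuous in $x\in X$ in the $\mathcal{C}^\infty$ topology, such that $f_{tx}=tf_x$ and $\ind(V_x)\leqslant\kappa$.
\end{proposition}

Fix an open disc $B$ with $\overline B\subset\Omega$ and a nonzero function $\chi\in\mathcal{C}_c^\infty(B)$ with $\chi\geqslant0$. A \emph{local perturbation} is a form
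\[
r(\varphi)=\int_B\left(S\nabla\varphi\cdot\nabla\varphi+W\varphi^2\right)dA,
\]
where $W$ and the nonnegative symmetric matrix $S$ are smooth and compactly supported in $B$.

\subsection{Isolating a two-dimensional kernel.}
For $x=(u_1,u_2)\in X$, let $\Pi_x$ be the orthogonal projection onto the plane spanned by $u_1$ and $u_2$, and put
\[
s_x(\varphi)=\int_B\chi\left[\det\begin{pmatrix}u_1&u_2&\varphi\\ \partial_1u_1&\partial_1u_2&\partial_1\varphi\\ \partial_2u_1&\partial_2u_2&\partial_2\varphi\end{pmatrix}\right]^2dA .
\]
Expanding the square and integrating the mixed term by parts shows that $s_x$ is a local perturbation. It is nonnegative and invariant under $\Sph^1$, and $u_1,u_2$ lie in its kernel.

\begin{lemma}\label{lem:isolate}
There is $\delta>0$ such that, for all $x\in X$, the operator $T_x$ associated with the form $q+\delta s_x+\norm{\Pi_x\,\cdot\,}^2$ is invertible and has exactly $\kappa$ negative eigenvalues. Moreover, $T_xu_l=u_l$ for $l=1,2$.
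\end{lemma}

\begin{proof}
We first show that every $\varphi\in\mathcal{K}$ with $s_x(\varphi)=0$ is a combination of $u_1$ and $u_2$. By unique continuation, there is an open subset of $\{\chi>0\}$ on which $u_1\neq0$ and $v=u_2/u_1$ has no critical points. There the determinant equals $u_1^3$ times the Jacobian of $(v,\varphi/u_1)$. Hence $\varphi/u_1=G(v)$ locally, for some smooth function $G$. Both $v$ and $G(v)$ solve $\dv(u_1^2\nabla\,\cdot\,)=0$, so $G''=0$. Thus $\varphi$ is a combination of $u_1$ and $u_2$ on an open set, and therefore on $\Omega$.

On $H\cap\mathcal{N}^\perp$, the three terms of the form are nonnegative. By what we have just proved, they vanish simultaneously only at $\varphi=0$. On $\mathcal{N}$ we have $\Pi_x=0$, and the form is negative definite for small $\delta$, uniformly in $x$. By the min-max principle, $T_x$ has $\kappa$ negative eigenvalues and all its other eigenvalues are positive. The last assertion holds because $u_l$ is in the kernels of $q$ and $s_x$.
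\end{proof}

\subsection{Removing the boundary.}
Lemma~\ref{lem:approximation} provides smooth elliptic forms $q_j$ on $\Sph^2$ that approximate $q$. We now correct them so that each keeps a two-dimensional kernel close to the plane of $x$. This is the transversality argument of~\cite{CdV}, applied to a double eigenvalue and with a parameter.

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
For a real symmetric $2\times2$ matrix $a$, put
\[
W_{x,a}=\chi\sum_{l,l'}a_{ll'}u_lu_{l'} .
\]
Let $T_{j,x,a}$ be the operator in $L^2(\Sph^2)$ associated with the form
\[
q_j(\varphi)+\delta s_x(\varphi)+\int W_{x,a}\varphi^2dv+\norm{\Pi_x\varphi}^2 .
\]
Define $T_{\infty,x,a}$ in $L^2(\Omega)$ in the same way, with $q$ in place of $q_j$. By Lemma~\ref{lem:isolate}, there is $a_0>0$ such that $T_{\infty,x,a}$ is invertible and has $\kappa$ negative eigenvalues for all $x$ and all $\abs a\leqslant a_0$. Here $\abs a$ is the Hilbert--Schmidt norm.

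For large $\mu$, Lemma~\ref{lem:resolvent} shows that $R_j=(T_{j,x,a}+\mu)^{-1}$ converges in norm to $(T_{\infty,x,a}+\mu)^{-1}$, extended by zero. The convergence is uniform in $x$ and $\abs a\leqslant a_0$, by compactness. The negative eigenvalues of $T_{j,x,a}$ correspond to the eigenvalues of $R_j$ greater than $1/\mu$. Hence, for large $j$, the operator $T_{j,x,a}$ is invertible and has $\kappa$ negative eigenvalues, and
\[
T_{j,x,a}^{-1}=R_j(1-\mu R_j)^{-1}\longrightarrow T_{\infty,x,a}^{-1}
\]
in norm, uniformly in $x$ and $a$.

Consider the symmetric matrices
\[
\mathcal{M}_j(x,a)=\left(\left\langle T_{j,x,a}^{-1}u_l,u_{l'}\right\rangle\right)_{l,l'=1,2}.
\]
The derivative of $\mathcal{M}_j$ with respect to $a$, in the direction $b$, has entries
\[
-\int W_{x,b}\,\big(T_{j,x,a}^{-1}u_l\big)\big(T_{j,x,a}^{-1}u_{l'}\big)\,dv .
\]
So $\mathcal{M}_j\to\mathcal{M}_\infty$ and $\partial_a\mathcal{M}_j\to\partial_a\mathcal{M}_\infty$ uniformly. We have $\mathcal{M}_\infty(x,0)=\mathrm{Id}$, and $\Lambda_x=\partial_a\mathcal{M}_\infty(x,0)$ satisfies
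\[
\operatorname{tr}(b\,\Lambda_xb)=-\int\chi\Big(\sum_{l,l'}b_{ll'}u_lu_{l'}\Big)^2dv .
\]
This is negative for $b\neq0$, since otherwise $u_2/u_1$ would be constant on an open set. Thus $\Lambda_x$ is invertible.

Consequently, for $j$ large, the map $a\mapsto a-\Lambda_x^{-1}(\mathcal{M}_j(x,a)-\mathrm{Id})$ is a contraction of a small closed ball centred at $0$, uniformly in $x$. Fix such a $j$. We obtain a continuous function $a(x)$ with $\mathcal{M}_j(x,a(x))=\mathrm{Id}$. By uniqueness of the fixed point, $W_{x,a(x)}$ does not change when the frame $x$ is rotated.

Put
\[
L_x=T_{j,x,a(x)}-\Pi_x,\qquad \varphi_l=T_{j,x,a(x)}^{-1}u_l .
\]
The equality $\mathcal{M}_j=\mathrm{Id}$ says that $\Pi_x\varphi_l=u_l$. Hence $\varphi_1$ and $\varphi_2$ are linearly independent, and $L_x\varphi_l=0$. Since $\Pi_x$ has rank two, $L_x$ has at most $\kappa+2$ nonpositive eigenvalues. At least two of them are zero, so its index is at most $\kappa$.

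The operator $L_x$ is a differential operator on $\Sph^2$. Its form is
\[
\int_{\Sph^2}\left(\langle A_x\nabla\varphi,\nabla\varphi\rangle-U_x\varphi^2\right)dv,
\]
where the positive definite tensor $A_x$ and the function $U_x$ are smooth, invariant under $\Sph^1$, and continuous in $x$ in the $\mathcal{C}^\infty$ topology. By elliptic regularity, $\varphi_1+i\varphi_2$ is also continuous in this topology. It is equivariant by construction.

It remains to reduce $L_x$ to the form~\eqref{eq:S}. Write $A_x=\varrho_x^2A_x^0$, with $\varrho_x>0$ and $\det A_x^0=1$. The substitution $\tilde\varphi=\varrho_x\varphi$ replaces $A_x$ by $A_x^0$ and changes the potential. The leading term is now the Dirichlet integral of a smooth conformal structure. There is a unique conformal diffeomorphism from the standard sphere to this structure that preserves orientation and fixes $0$, $1$ and $\infty$. It depends continuously on the structure in the $\mathcal{C}^\infty$ topology~\cite{EE,ES}. Pulling back the form and the function $\varrho_x(\varphi_1+i\varphi_2)$ by this diffeomorphism gives $V_x$ and $f_x$.
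\end{proof}

\subsection{The nullity bound.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\ind q\leqslant p-1$ and $\nul q\geqslant p+1$. Choose $\mathcal{K}_0$ of dimension $p+1$. Proposition~\ref{prop:transfer} and Theorem~\ref{thm:family} give $e^{p-1}=0$ in $H^{2p-2}(X/\Sph^1)$.

On the other hand, the map $(u_1,u_2)\mapsto[u_1+iu_2]$ identifies $X/\Sph^1$ with the quadric
\[
\{z_0^2+\ldots+z_p^2=0\}\subset\CP^p ,
\]
and it identifies $e$ with the hyperplane class, up to sign. This quadric has complex dimension $p-1$ and degree $2$. So $e^{p-1}$ takes the value $\pm2$ on its fundamental class. Since $p$ is odd, this is a contradiction.
\end{proof}

\section{Applications.}\label{sec:applications}

\subsection{Eigenvalues of membranes.}

\begin{proof}[Proof of Theorem~\ref{thm:membranes}]
Take $V=\lambda_k-W$ in~\eqref{eq:q}. For the Dirichlet problem we use case (D). For the boundary condition $\partial_\nu\varphi=\sigma\varphi$, with $\sigma\in L^\infty(\partial\Omega)$ of arbitrary sign, we use case (R). The index of $q$ is the number of eigenvalues strictly below $\lambda_k$, so it is at most $k-1\leqslant p(k)-1$. The nullity of $q$ is $\mult(\lambda_k)$. Theorem~\ref{thm:main} gives the result.
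\end{proof}

\begin{remark}
Taking $V=\lambda_k\rho-W$, we get the same bound for a membrane with a smooth, bounded and positive density $\rho$.
\end{remark}

\subsection{Steklov eigenvalues.}

\begin{proof}[Proof of Theorem~\ref{thm:Steklov}]
We use case (R) with $V=0$ and $\sigma=\sigma_k\rho$. The space $H^1(\Omega)$ is the $q$-orthogonal sum of $H_0^1(\Omega)$, on which $q$ is positive definite, and of the space of harmonic functions. Hence the index of $q$ is the number of Steklov eigenvalues strictly below $\sigma_k$, and its nullity is $\mult(\sigma_k)$. Theorem~\ref{thm:main} applies with $p=p(k)$.
\end{proof}

\appendix
\section{Approximation by smooth forms on the sphere.}\label{appendix}

We keep the notation of Section~\ref{sec:transfer}. The arguments are of the usual $\Gamma$-convergence type. We give them because no boundary regularity is assumed in case (D).

\begin{lemma}\label{lem:approximation}
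There are a constant $\mu_0$ and forms
\[
q_j(\varphi)=\int_{\Sph^2}\left(a_j\abs{\nabla\varphi}^2+U_j\varphi^2\right)dv-\int_\Omega V_j\varphi^2dA,\qquad\varphi\in H^1(\Sph^2),
\]
with smooth $a_j>0$, smooth $U_j\geqslant 0$ and $V_j\in\mathcal{C}_c^\infty(\Omega)$, which have the following properties.
\begin{enumerate}
\item $q_j(\varphi)+\mu_0\norm\varphi^2\geqslant\norm\varphi^2+\frac12\int_B\abs{\nabla\varphi}^2dA$.
\item If $q_j(\varphi_j)+\mu_0\norm{\varphi_j}^2$ is bounded, then a subsequence of $\varphi_j$ converges to some $\varphi\in H$, strongly in $L^2(\Sph^2)$ and weakly in $H^1(B)$. Along it, $q(\varphi)\leqslant\liminf q_j(\varphi_j)$.
\item Every $\varphi\in H$ is the limit, in $L^2(\Sph^2)$ and in $H^1(B)$, of a sequence $\varphi_j$ such that $q_j(\varphi_j)\to q(\varphi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By a diagonal argument, it suffices to check (3) on a dense subset of $H$.

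\emph{Case} (D). Let $K_j$ be a compact exhaustion of $\Omega$. Take $\chi_j\in\mathcal{C}_c^\infty(\Omega)$, with values in $[0,1]$, equal to $1$ near $K_j$. Put $a_j=1$ and $V_j=\chi_jV$. Choose $U_j$ vanishing on $K_j$ and such that $U_j\geqslant j+\abs{\nabla\chi_j}^2$ wherever $\chi_j\neq1$.

Property (1) holds because the $V_j$ are uniformly bounded. In (2), the sequence $\varphi_j$ is bounded in $H^1(\Sph^2)$, the sequence $\chi_j\varphi_j$ is bounded in $H_0^1(\Omega)$, and $(1-\chi_j)\varphi_j\to0$ in $L^2$. The claim follows from Rellich's theorem and weak lower semicontinuity. For $\varphi\in\mathcal{C}_c^\infty(\Omega)$, property (3) holds with $\varphi_j=\varphi$.

\emph{Case} (R). The functional $F\mapsto\int_\Omega VF\,dA+\int_{\partial\Omega}\sigma F\,ds$ is bounded on the reflexive space $W^{1,3/2}(\Omega)$. By the Hahn--Banach theorem, it is a limit in norm of functionals $F\mapsto\int_\Omega V_jF\,dA$ with $V_j\in\mathcal{C}_c^\infty(\Omega)$. Multiplication is bounded from $H^1(\Omega)\times H^1(\Omega)$ to $W^{1,3/2}(\Omega)$. Hence the forms $\int_\Omega V_j\varphi^2dA$ converge in norm on $H^1(\Omega)$ to $\int_\Omega V\varphi^2dA+\int_{\partial\Omega}\sigma\varphi^2ds$.

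Let $\mathrm{d}$ be the distance to $\Omega$. Choose $j^{-3}\leqslant a_j\leqslant1$ and $0\leqslant U_j\leqslant j$ such that
\[
(a_j,U_j)=(1,0)\ \text{ on }\Omega,\qquad (a_j,U_j)=(j^{-3},j)\ \text{ on }\{\mathrm{d}\geqslant j^{-5}\}.
\]
After discarding finitely many $j$, property (1) follows from the trace inequality, even with $\Omega$ in place of $B$.

In (2), the sequence $\varphi_j$ is bounded in $H^1(\Omega)$, and
\[
\int_{\{\mathrm{d}\geqslant j^{-5}\}}\varphi_j^2\,dv\leqslant Cj^{-1},\qquad\norm{\varphi_j}_{H^1(\Sph^2)}^2\leqslant Cj^3 .
\]
Since $\Omega$ is Lipschitz, the layer $\{0<\mathrm{d}<t\}$ has area $O(t)$. The H\"older and Sobolev inequalities give
\[
\int_{\{0<\mathrm{d}<j^{-5}\}}\varphi_j^2\,dv\leqslant Cj^{-4}\norm{\varphi_j}_{L^{10}}^2\leqslant Cj^{-1}.
\]
Thus $\varphi_j\to0$ in $L^2(\Sph^2\setminus\Omega)$, and (2) follows as before.

For (3), let $\varphi$ be the restriction to $\Omega$ of a smooth function on $\Sph^2$. Multiply this function by a cutoff which equals $1$ on $\{\mathrm{d}\leqslant j^{-2}\}$, vanishes on $\{\mathrm{d}\geqslant2j^{-2}\}$ and has gradient $O(j^2)$. The contribution of $\Sph^2\setminus\Omega$ to $q_j$ is then
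\[
O(j^{-2})\cdot O\left(1+j^{-3}j^4+j\right)=O(j^{-1}). \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:resolvent}
Let $r_j$ and $r$ be local perturbations such that the coefficients of $r_j$ converge uniformly to those of $r$. Let $\Pi_j\to\Pi$ in norm, where these are orthogonal projections onto subspaces of $L^2(\Omega)$. Let $T_j$ and $T$ be the operators associated with $q_j+r_j+\norm{\Pi_j\,\cdot\,}^2$ and $q+r+\norm{\Pi\,\cdot\,}^2$. Then, for large $\mu$,
\[
(T_j+\mu)^{-1}\longrightarrow(T+\mu)^{-1}
\]
in the operator norm of $L^2(\Sph^2)$, where the limit is extended by zero on $L^2(\Sph^2\setminus\Omega)$.
\end{lemma}

\begin{proof}
Let $g_j\rightharpoonup g$ weakly in $L^2(\Sph^2)$. The function $\varphi_j=(T_j+\mu)^{-1}g_j$ minimizes
\[
q_j(\varphi)+r_j(\varphi)+\norm{\Pi_j\varphi}^2+\mu\norm\varphi^2-2\langle g_j,\varphi\rangle .
\]
By property (1) of Lemma~\ref{lem:approximation}, the sequence $\varphi_j$ satisfies the hypothesis of (2). Let $\varphi$ be the limit of a subsequence. The form $r$ is weakly lower semicontinuous on $H^1(B)$, because $S\geqslant0$. So (2) and (3) show that $\varphi$ minimizes the corresponding functional for $T$ and $g$ on $H$. This minimizer is unique, and hence the whole sequence $\varphi_j$ converges strongly to $(T+\mu)^{-1}g$.

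The operator $(T+\mu)^{-1}$ is compact, so $(T+\mu)^{-1}g_j$ has the same limit. Every bounded sequence in $L^2(\Sph^2)$ has a weakly convergent subsequence, and the convergence in norm follows.
\end{proof}

\begin{thebibliography}{CCMM91}

\bibitem[Aro57]{Aronszajn}
N.~Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem[BHP01]{BHP}
R.~C. Baker, G.~Harman, and J.~Pintz, \emph{The difference between consecutive primes, II}, Proc. London Math. Soc. \textbf{83} (2001), 532--562.

\bibitem[BH22]{BH}
P.~B\'erard and B.~Helffer, \emph{Upper bounds on eigenvalue multiplicities for spheres and plane domains revisited}, arXiv:2202.06587.

\bibitem[Bes80]{Besson}
G.~Besson, \emph{Sur la multiplicit\'e de la premi\`ere valeur propre des surfaces riemanniennes}, Ann. Inst. Fourier \textbf{30} (1980), 109--128.

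\bibitem[Che76]{Cheng}
S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. \textbf{51} (1976), 43--55.

\bibitem[Coh76]{Cohen}
F.~R. Cohen, \emph{The homology of $\mathcal{C}_{n+1}$-spaces, $n\geqslant0$}, in: The homology of iterated loop spaces, Lecture Notes in Math. \textbf{533}, Springer, 1976, 207--351.

\bibitem[CCMM91]{CCMM}
F.~R. Cohen, R.~L. Cohen, B.~M. Mann, and R.~J. Milgram, \emph{The topology of rational functions and divisors of surfaces}, Acta Math. \textbf{166} (1991), 163--221.

\bibitem[CdV88]{CdV}
Y.~Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de transversalit\'e d'Arnold}, Comment. Math. Helv. \textbf{63} (1988), 184--193.

\bibitem[EE69]{EE}
C.~J. Earle and J.~Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. \textbf{3} (1969), 19--43.

\bibitem[ES70]{ES}
C.~J. Earle and A.~Schatz, \emph{Teichm\"uller theory for surfaces with boundary}, J. Differential Geom. \textbf{4} (1970), 169--185.

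\bibitem[FR78]{FR}
E.~R. Fadell and P.~H. Rabinowitz, \emph{Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems}, Invent. Math. \textbf{45} (1978), 139--174.

\bibitem[FS11]{FS}
A.~Fraser and R.~Schoen, \emph{The first Steklov eigenvalue, conformal geometry, and minimal surfaces}, Adv. Math. \textbf{226} (2011), 4011--4030.

\bibitem[Ful98]{Fulton}
W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HHN99]{HHN}
M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, and N.~Nadirashvili, \emph{On the multiplicity of eigenvalues of the Laplacian on surfaces}, Ann. Global Anal. Geom. \textbf{17} (1999), 43--48.

\bibitem[HMN99]{HMN}
T.~Hoffmann-Ostenhof, P.~W. Michor, and N.~Nadirashvili, \emph{Bounds on the multiplicity of eigenvalues for fixed membranes}, Geom. Funct. Anal. \textbf{9} (1999), 1169--1188.

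\bibitem[Jam16]{Jammes}
P.~Jammes, \emph{Multiplicit\'e du spectre de Steklov sur les surfaces et nombre chromatique}, Pacific J. Math. \textbf{282} (2016), 145--171.

\bibitem[KKP14]{KKP}
M.~Karpukhin, G.~Kokarev, and I.~Polterovich, \emph{Multiplicity bounds for Steklov eigenvalues on Riemannian surfaces}, Ann. Inst. Fourier \textbf{64} (2014), 2481--2502.

\bibitem[Nad88]{Nadirashvili}
N.~S. Nadirashvili, \emph{Multiple eigenvalues of the Laplace operator}, Math. USSR-Sb. \textbf{61} (1988), 225--238.

\bibitem[Spa66]{Spanier}
E.~H. Spanier, \emph{Algebraic topology}, McGraw-Hill, 1966.

\bibitem[TT08]{TT}
I.~A. Taimanov and S.~P. Tsarev, \emph{Two-dimensional rational solitons and their blowup via the Moutard transformation}, Theoret. and Math. Phys. \textbf{157} (2008), 1525--1541.

\bibitem[Vek62]{Vekua}
I.~N. Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.

\end{thebibliography}

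\end{document}
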